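\documentclass[11pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Pe}{P_{\rm e}}

\begin{document}

\title{The Expurgated Bound in Polynomial Time: Error Floors, List Decoding, and Error Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a binary code of block length $N$ and rate $R$, and let the Bhattacharyya parameter $Z(W)$ of the channel decrease. For polar codes, the block error probability $\Pe$ decays roughly as $Z(W)^{\sqrt N}$. The best known codes achieve $Z(W)^{\delta N}$, where $\delta$ is the Gilbert--Varshamov distance. This is Gallager's expurgated bound, and it refers to maximum-likelihood decoding. We show that, at every rate, it can be attained in polynomial time on all sufficiently good channels.

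First, for any $\delta\in(0,1/2)$ and any $R<1-h_2(\delta)$, we give a randomized construction of binary linear codes with a polynomial-time decoder such that $\Pe\le 2Z(W)^{\delta N}$ for every binary memoryless symmetric channel with $Z(W)\le Z^*(\delta)$. The threshold $Z^*(\delta)$ is explicit and does not depend on $N$.

Second, these codes have relative distance $\delta$ and can be list decoded in polynomial time beyond the Johnson radius. In earlier work, codes on the Gilbert--Varshamov bound could be decoded up to half their distance only at rates below about $0.02$.

Third, we improve the Blokh--Zyablov error exponent at all rates between zero and capacity. Close to capacity, the fraction of the optimal exponent attained in polynomial time grows from $1/4$ to $9/16$.
\end{abstract}

\section{Introduction}\label{sec:intro}

{\bf The Price of Efficient Decoding.} The block length $N$, the rate $R$, the error probability $\Pe$, and the quality of the channel $W$ are usually related by fixing some of them and letting the others vary. Mondelli, Hassani, and Urbanke \cite{MHU} do this for polar codes \cite{Ari} in four regimes. In each regime, one can ask whether an efficient decoder can match the best codes under maximum-likelihood (ML) decoding.

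In the \emph{scaling exponent} and \emph{moderate deviations} regimes, the rate tends to capacity. Here, polar codes with large kernels come arbitrarily close to the optimal powers of $N$ \cite{FHMV,GRY,WD}. This paper concerns the two regimes in which the rate is fixed.

In the \emph{error exponent} regime, $W$ is fixed and $N$ grows. The benchmark is $\Pe\approx 2^{-NE}$, where $E$ is the random coding exponent or, at lower rates, the larger expurgated exponent \cite{Gal}.

In the \emph{error floor} regime, the code is fixed and $W$ improves. For polar codes, $\Pe$ behaves roughly as $Z(W)^{\sqrt N}$ \cite{MHU}. The benchmark is again the expurgated bound. If $R=1-h_2(\delta)$, so that $\delta$ is the Gilbert--Varshamov (GV) distance, it reads
\begin{equation}\label{eq:ex}
\Pe\le Z(W)^{\delta N(1-o(1))}\qquad\text{for } Z(W)\le \frac{\delta}{1-\delta}.
\end{equation}
To attain \eqref{eq:ex}, the code must lie on the GV bound, and the decoder must work strictly beyond half of its minimum distance.

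{\bf Existing Results.} Concatenation gives a positive error exponent in polynomial time \cite{For}. To our knowledge, the best published exponent for general channels is that of the multilevel codes of Blokh and Zyablov \cite{BZ}. Close to capacity, it is a quarter of the optimum. Multilevel codes are list decoded in \cite{GR}.

Thommesen \cite{Tho} proved that concatenated codes with random inner codes reach the GV bound. Guruswami and Indyk \cite{GI} decoded them up to half their distance for rates up to about $10^{-4}$. The range was later extended to about $0.02$ \cite{Rud,HRW}. At higher rates, the inner decoders return lists that are too long for the outer decoders used in these works.

Recently, Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCPZZ} list decoded Reed--Solomon codes up to capacity by interpolating in \emph{hidden derivatives} of the message; see also \cite{Jer,HKS}. Their last step solves a differential equation by the method of \cite{Kop}, which needs large characteristic. Concatenation into a binary \emph{linear} code needs characteristic $2$.

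{\bf Contribution of the Present Work.} We give a new decoder for multilevel concatenated codes, which uses the layers that are not yet decoded in order to decode the current one. It has the following consequences.
\begin{enumerate}
\item \emph{Error floors: the expurgated bound.} At every rate, there are linear codes that attain \eqref{eq:ex} in polynomial time on all channels with $Z(W)\le Z^*(\delta)$. As $Z^*(\delta)\to1$ for $\delta\to1/2$, every nontrivial channel has an interval of rates on which the expurgated exponent is attained in polynomial time.
\item \emph{List decoding at the GV bound.} The same codes approach the GV bound and can be list decoded, also from soft information, beyond the Johnson radius.
\item \emph{Error exponent.} We improve the Blokh--Zyablov exponent at all rates between zero and capacity. Close to capacity, we obtain $9/16$ of the optimum.
\end{enumerate}
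We do not reach the full random coding exponent. The constructions are randomized, and the constants in the running time are far too large for practical use.

Hidden derivatives come from \cite{BCPZZ}, multiplicities that depend on likelihoods from \cite{KV}, random inner maps from \cite{Tho}, and the decoder for a single layer from \cite{GX}. The new ingredient is interpolation \emph{modulo the ideal of the equations already found}. We never solve these equations. Instead, we show that, once no further equation can be found, the ideal reveals a short list of candidates for many blocks. Part of this proof is a leave-one-out argument of the kind used in learning theory \cite{BE}.

Section \ref{sec:prel} collects the background. Section \ref{sec:look} describes and analyzes the decoder. Section \ref{sec:floor} treats error floors and list decoding, and Section \ref{sec:exp} treats the error exponent. Section \ref{sec:concl} lists open questions. Auxiliary lemmas are proved in the Appendix.

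\section{Preliminaries}\label{sec:prel}

Logarithms are in base $2$, $h_2$ is the binary entropy function, $[K]=\{1,\dots,K\}$, and $|x|$ is the Hamming weight of $x$. By an \emph{efficient family} we mean the following. For infinitely many $N$, a randomized polynomial-time algorithm outputs a generator matrix of a binary linear code of length $N$ and a deterministic polynomial-time decoder, and these have the stated properties with probability $1-o(1)$. The polynomials may depend on all the fixed parameters.

Let $W$ be a binary memoryless symmetric channel (BMSC) with capacity $I(W)$ and Bhattacharyya parameter $Z(W)=\sum_y\sqrt{W(y|0)W(y|1)}$. For $\rho\in(0,1]$, let
\[
E_0(\rho)=-\log\sum_y\Big(\tfrac12W(y|0)^{\frac1{1+\rho}}+\tfrac12W(y|1)^{\frac1{1+\rho}}\Big)^{1+\rho},
\]
and let $p_\rho(\cdot|y)$ be the distribution on $\{0,1\}$ proportional to $W(y|\cdot)^{1/(1+\rho)}$. By symmetry, if $Y$ is the output for the input $x$, then
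\begin{equation}\label{eq:tilt}
\Ex\big[p_\rho(x|Y)^{-\rho}\big]=2^{\rho-E_0(\rho)}.
\end{equation}
The inverse of the random coding exponent is
\[
R_{\rm r}(E)=\max\Big\{0,\ \sup_{0<\rho\le1}\frac{E_0(\rho)-E}{\rho}\Big\}.
\]

Let $\sigma\ge4$ be a power of $2$, and let $q=\sigma^2$. For each $e\ge2$, the Garcia--Stichtenoth tower \cite{GS} contains a separable extension $F$ of $\F_q(X)$ of degree $\sigma^{e-1}$ and genus $g\le\sigma^e$ with two properties. The pole of $X$ is totally ramified, and we call $P_\infty$ the place above it. In addition, $\sigma^2-\sigma$ other rational places split completely. This gives $K=(\sigma-1)\sigma^e$ rational places $P_1,\dots,P_K$, with local rings $\mathcal O_j$ and local parameters $T_j=X-X(P_j)$. By the Hurwitz formula, the different $\mathfrak D$ of $F/\F_q(X)$ has degree $2g-2+2\sigma^{e-1}$. Hence,
\begin{equation}\label{eq:genus}
g\le \frac K{\sigma-1},\qquad \deg\mathfrak D\le \frac{4K}\sigma .
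\end{equation}
The Riemann--Roch space $\cL(kP_\infty)$ has dimension at least $k+1-g$, and its nonzero elements have at most $k$ zeros. For $k=O(K)$, a basis of this space and $O(K)$ terms of its expansions at the places $P_j$ can be computed in polynomial time \cite{Shum,Hess}.

The Hasse derivatives $f^{[i]}$ of $f\in F$ are defined by $f(X+\Delta)=\sum_i f^{[i]}\Delta^i$. If $f\in\mathcal O_j$, then $f=\sum_if^{[i]}(P_j)T_j^i$. The next bound is proved in Appendix \ref{app:poles}.

\begin{lemma}[Poles of Derivatives]\label{lm:poles}
If $f\in\cL(kP_\infty)$, then $f^{[i]}\in\cL(kP_\infty+4i\mathfrak D)$.
\end{lemma}

\section{Multilevel Decoding with Lookahead}\label{sec:look}

This section proves the theorem from which all our results follow. We state it in Section \ref{sub:stat}, reduce it to two lemmas in Section \ref{sub:constr}, and prove the main lemma in Section \ref{sub:main}.

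\subsection{Main Result: Statement and Discussion}\label{sub:stat}

A \emph{profile} is a concave, nondecreasing, continuously differentiable function $A:[0,1]\to[0,1]$ with $A(0)=0$ and $A'(0)=1$. For $w\in[0,1]$, let $\alpha_w=\max\{\alpha: A'(\alpha)\ge w\}$. Then $\alpha_w$ is nonincreasing in $w$, and $A'(\alpha_w)=w$ whenever $\alpha_w<1$. By Fubini's theorem,
\begin{equation}\label{eq:area}
A(\alpha)=\int_0^1\min(\alpha,\alpha_w)\,dw,\qquad A(\alpha_w)-w\alpha_w=\int_w^1\alpha_{w'}\,dw'.
\end{equation}

We split a word $x$ of length $N=mK$ into blocks $x_1,\dots,x_K\in\F_2^m$, and we denote by $\alpha(x)$ the fraction of nonzero blocks. For a product distribution $p$ on $\{0,1\}^N$ and $J\subseteq[K]$, we write $p(x_J)$ for the marginal probability of the blocks in $J$.

\begin{theorem}[Decoding with Lookahead]\label{th:main}
Let $A$ be a profile, let $\varepsilon\in(0,1/10)$, and let $U=\lceil1/\varepsilon\rceil$. There are arbitrarily large constants $m$ for which an efficient family of codes $\cC$ of length $N=mK$ has the following properties.
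\begin{enumerate}
\item[(i)] The rate is at least $1-A(1)-8\varepsilon$.
\item[(ii)] Over the randomness of the construction, $\Prob(x\in\cC)\le2^{-N(A(\alpha(x))+\varepsilon)}$ for every $x\ne0$.
\item[(iii)] The decoder receives a product distribution $p^{(w)}$ for each $w\in\{0,1/U,\dots,1-1/U\}$ with $\alpha_w<1$. For all such inputs, it returns a list of codewords that contains every $x\in\cC$ such that, for each of these $w$,
\begin{equation}\label{eq:cond}
\log\frac1{p^{(w)}(x_J)}-wm|J|\ \le\ \frac N2\big(A(\alpha_w)-w\alpha_w\big)\qquad\text{for all $J\subseteq[K]$ with } |J|\ge\alpha_wK .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{rmk}[Meaning of \eqref{eq:cond}]
The layer at depth $w$ has an outer code of redundancy about $\alpha_w$. When the decoder reaches this layer, it knows $wm$ bits about each block. Hence, the left side of \eqref{eq:cond} is the uncertainty that remains in the blocks of $J$. By \eqref{eq:area}, the right side is half of the redundancy of all the remaining layers. Classical multistage decoding ignores these layers, which corresponds to a right side equal to $0$. The factor $1/2$ is the ratio $\log\sigma/\log q$.
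\end{rmk}

\subsection{Construction: Proof of Theorem \ref{th:main}}\label{sub:constr}

We choose the constants in the following order. Set $\eta=\varepsilon/(13U)$. Let $\cP$ be a finite set of positive distributions on $\{0,1\}$ such that, for every distribution $p$, some $p'\in\cP$ satisfies $p'\ge2^{-\eta}p$ pointwise. Set $\kappa=\lceil(\log|\cP|+5)/\eta^3\rceil$. Take $\sigma=2^\Lambda$ so large that
\begin{equation}\label{eq:Lambda}
\sigma\ge1+4/\varepsilon,\qquad \log(4\Lambda+12)+272\le2\eta\Lambda .
\end{equation}
Take an integer $n$ that is large in terms of all these constants, and set $m=2\Lambda nU$. In particular, $\kappa\le\eta m$ and $m\ge2/\varepsilon$. Finally, let $K$ grow along the tower. Note that $g\le\varepsilon K/4$.

For each $j\in[K]$, pick independently a uniformly random $\F_2$-linear map
\[
\phi_j=(\phi_{j,0},\dots,\phi_{j,U-1}):\F_2^m\to(\F_q^n)^U .
\]
\emph{Layer $u$} of $x$ is the word $(\phi_{j,u}(x_j))_{j\in[K]}$, which consists of $N/U$ bits. If $\alpha_{u/U}+4\varepsilon\ge1$, we call the layer \emph{trivial} and set $\cC_u=\{0\}$. Otherwise, set
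\[
k_u=\lfloor(1-\alpha_{u/U}-4\varepsilon)K\rfloor,
\]
and let $\cC_u$ consist of the words $(f(P_j))_{j\in[K]}$, $f\in\cL(k_uP_\infty)^n$, that satisfy $\lceil\varepsilon N/U\rceil$ uniformly random binary parity checks. The trivial layers come first, and $k_u$ is nondecreasing in $u$. The code $\cC$ consists of all $x$ whose layer $u$ lies in $\cC_u$ for every $u$ and that satisfy $\lceil\varepsilon N\rceil$ further random parity checks.

The decoder alternates between the next two lemmas. Both hold with probability $1-o(1)$, simultaneously for all inputs and all nontrivial layers $u$. The first follows \cite{GX} and is proved in Appendix \ref{app:layer}. The second is proved in Section \ref{sub:main}.

\begin{lemma}[From Short Lists to a Layer]\label{lm:layer}
Given $K$ subsets of $\F_q^n$ of size at most $2^\kappa$, one can list in polynomial time all words of $\cC_u$ whose $j$-th symbol lies in the $j$-th subset for at least $k_u+\varepsilon K$ indices $j$.
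\end{lemma}

\begin{lemma}[From Soft Information to Short Lists]\label{lm:short}
Let $w=u/U$, and let $x\in\cC$ satisfy \eqref{eq:cond}. Given $p^{(w)}$ and the layers $0,\dots,u-1$ of $x$, one can compute in polynomial time a collection of sequences $(\cH_1,\dots,\cH_K)$ of subsets of $\F_2^m$ of size $2^\kappa$. For one of these sequences, $x_j\in\cH_j$ for at least $k_u+\varepsilon K$ indices $j$.
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{th:main}]
By \eqref{eq:area}, $\frac1U\sum_u\alpha_{u/U}\le A(1)+\varepsilon$. Hence, the redundancy of $\cC$ is at most $N(A(1)+7\varepsilon+g/K)+O(1)$, which gives (i).

Let $x\neq0$, and let $J$ be its set of nonzero blocks. The values $\phi_j(x_j)$, $j\in J$, are independent and uniform. The evaluation code of $\cL(k_uP_\infty)$ has distance at least $K-k_u>\alpha_{u/U}K+1$. Thus, a uniform word supported on $J$ belongs to it with probability at most $q^{-\min(|J|,\alpha_{u/U}K)}$. The same bound holds for trivial layers. Multiply over the $nU$ components and the last $\lceil\varepsilon N\rceil$ checks. Since $\frac1U\sum_u\min(\alpha,\alpha_{u/U})\ge A(\alpha)$, we obtain (ii).

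To decode, we recover the layers in order. For a nontrivial layer $u$ and each candidate for the previous layers, we apply Lemma \ref{lm:short}. Then we apply Lemma \ref{lm:layer} to the sets $\phi_{j,u}(\cH_j)$. As $U$ is a constant, the number of candidates stays polynomial, and one candidate equals $(\phi_j(x_j))_j$. Since $\Ex|\ker\phi_j|\le2$, the expected number of nonzero codewords with all layers equal to $0$ is at most $2^{K-\varepsilon N}=o(1)$. Therefore, $x$ is obtained from its layers by Gaussian elimination.
\end{IEEEproof}

\subsection{Interpolation Modulo an Ideal: Proof of Lemma \ref{lm:short}}\label{sub:main}

Round each coordinate of $p^{(w)}$ to $\cP$, and let $p_j$ be the resulting distribution on block $j$. Write $\phi_j=(\phi_j^-,\phi_j^+)$, where $\phi_j^-$ collects the layers before $u$. The values $a_j=\phi_j^-(x_j)\in\F_2^{wm}$ are known. Let $s=n(U-u)$, so that $m/(2U)\le s\Lambda\le m/2$. We have $\phi_j^+(x_j)=f(P_j)$ for some
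\[
f=(f_1,\dots,f_s)\in\prod_{v\ge u}\cL(k_vP_\infty)^n .
\]

We work with polynomials $Q$ over $F$ in the variables $Y_{\nu,i}$, $\nu\in[s]$, $i\ge0$. Denote by $Q(f)\in F$ the result of the substitution $Y_{\nu,i}=f_\nu^{[i]}$. An ideal $\fa$ \emph{vanishes at $f$} if $Q(f)=0$ for all $Q\in\fa$. For an integer $\beta\ge1$, give $Y_{\nu,i}$ the weight $i+\beta$, and let $|Q|_\beta$ be the weighted degree of $Q$. Let $H_\beta(D)$ be the dimension over $F$ of the space $\{Q:|Q|_\beta\le D\}$ modulo $\fa$. Set
\[
\xi=2^{-1/\sigma},\qquad \Phi(\beta)=(1-\xi)\sum_{D\ge0}\xi^DH_\beta(D).
\]
If $\fa$ is proper, then $1\le\Phi(\beta)\le\Phi_{\max}=\prod_{i\ge1}(1-\xi^i)^{-s}$. Let $\deg_v$ denote the degree in the variables of layer $v$. The following lemma, proved in Appendix \ref{app:mono}, supplies the unknowns of the interpolation.

\begin{lemma}[Many Monomials of Low Degree]\label{lm:mono}
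For every proper ideal $\fa$, there is $\beta\in\{3,\dots,\Lambda+3\}$ with the following properties. The integer $B=\lfloor\log(\Phi(\beta)/\Phi(\beta+1))\rfloor$ lies in $[0,s(\Lambda+1)]$. Furthermore, there is a set $\Omega$ of monomials, linearly independent modulo $\fa$, such that $\sum_{\omega\in\Omega}\xi^{|\omega|_\beta}\ge\Phi(\beta)/2$ and every $\omega\in\Omega$ satisfies $|\omega|_\beta\le15s\sigma^2$ and
\begin{equation}\label{eq:deg}
\deg\omega\le\sigma(B+s+4),\qquad \deg_v\omega\le\sigma n(\Lambda+2)\quad\text{for all } v\ge u .
\end{equation}
\end{lemma}

{\bf Local conditions.} Set $D_0=16s\sigma^2$, $D_1=D_0+m\sigma$, and $D_2=D_1+s\sigma$. Fix $j\in[K]$ and $c\in\F_q^s$. Introduce variables $G_{\nu,i}$, $i\ge1$, of weight $i+\beta$. They stand for the unknown Taylor coefficients of $f_\nu$ at $P_j$. Let $\psi_{j,c}$ be the substitution
\[
Y_{\nu,0}\mapsto c_\nu+T_jG_{\nu,1},\qquad Y_{\nu,i}\mapsto G_{\nu,i}+T_jG_{\nu,i+1}\quad(i\ge1).
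\]
Consider the polynomials $\psi_{j,c}(Q)$, with $Q\in\fa$ and $|Q|_1\le D_2$, that have coefficients in $\mathcal O_j$. Their reductions modulo $T_j$ form a subspace $\cN_{j,c}\subseteq\F_q[G]$. Let $H_{j,c}(D)$ be the dimension, modulo $\cN_{j,c}$, of the polynomials in $\F_q[G]$ of weight at most $D$. Define
\[
\zeta_j(c)=(1-\xi)\sum_{D=0}^{D_1}\xi^DH_{j,c}(D).
\]

Now let $Q$ have coefficients in $\mathcal O_j$. Replace $Y_{\nu,i}$ by the $i$-th Hasse derivative of the series $c_\nu+\sum_{l\ge1}G_{\nu,l}T_j^l$, and expand the result as $\sum_{l\ge0}Q_l(G)T_j^l$. The polynomial $Q_l\in\F_q[G]$ has weight at most $|Q|_\beta+l$. We say that $Q$ \emph{has order $r$ at $(j,c)$} if $Q_l\in\cN_{j,c}$ for all $l<r$. On polynomials with $|Q|_\beta\le D$, this amounts to at most
\begin{equation}\label{eq:ncond}
\sum_{l<r}H_{j,c}(D+l)
\end{equation}
linear conditions over $\F_q$. The next lemma is proved in Appendix \ref{app:local}.

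\begin{lemma}[Effect and Cost of Local Conditions]\label{lm:local}
Let $\fa$ be proper, and let $\beta\le\Lambda+3$.
\begin{enumerate}
\item[(i)] If $\fa$ vanishes at $f$ and $Q$ has order $r$ at $(j,f(P_j))$, then $Q(f)$ vanishes to order at least $r$ at $P_j$.
\item[(ii)] For every $c$, we have $\zeta_j(c)\le\Phi(\beta+1)$.
\item[(iii)] The average of $\zeta_j(c)$ over $c\in\F_q^s$ is at most $((4\Lambda+12)/\sigma)^s\,\Phi(\beta)$.
\end{enumerate}
\end{lemma}

{\bf The algorithm.} Set
\[
M=2^{(\eta-w)m}\Big(\frac{4\Lambda+12}{\sigma}\Big)^s .
\]
Given $\fa$ and $\beta$, assign to each $b\in\F_2^m$ the score
\[
t_j(b)=p_j(b)\,\mathbf 1\{\phi_j^-(b)=a_j\}\,\zeta_j(\phi_j^+(b)).
\]
Let $\cH_j$ consist of the $2^\kappa$ vectors of largest score, with ties broken in a fixed order. Let $\bar t_j=\sum_{b\notin\cH_j}t_j(b)$.

A \emph{guess} is a tuple of nonnegative integers $(\beta,B,C,D)$ with $3\le\beta\le\Lambda+3$, $B\le s(\Lambda+1)$, $C\le\lceil\log\Phi_{\max}\rceil$, and $D\le D_0$. Given a guess, define for each $b$ with $\phi_j^-(b)=a_j$
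\[
e_j(b)=\begin{cases}B-\kappa-7,& b\in\cH_j,\\ \lfloor\log(p_j(b)/M)\rfloor-7,& b\notin\cH_j.\end{cases}
\]
Note that $e_j(b)\le m$. Fix $S\subseteq[K]$, and call $j$ \emph{active} if $j\in S$ and $\bar t_j\le2^CM$. A \emph{solution} is a polynomial $Q$ such that:
\begin{itemize}
\item its coefficients lie in $\cL(\sigma KP_\infty)$, and its monomials satisfy $|\omega|_\beta\le D$ and \eqref{eq:deg};
\item it has order $\sigma e_j(b)$ at $(j,\phi_j^+(b))$, for every active $j$ and every $b$ with $\phi_j^-(b)=a_j$ and $e_j(b)>0$.
\end{itemize}
The \emph{child} of $\fa$ for this guess is the ideal generated by $\fa$ and all the solutions.

Let $D_*$ be the number of monomials with $|\omega|_1\le D_0$. Starting from the zero ideal, the algorithm builds the tree of children, for all guesses, down to depth $D_*+1$. For every node and every $\beta$, it outputs $(\cH_1,\dots,\cH_K)$. It does so for each of $\lceil(\log|\cP|+3)N\rceil$ sets $S$, which are drawn once, independently, when the code is constructed. To draw $S$, pick its size uniformly among the $\lceil\eta K\rceil$ largest values in $[K]$, and then pick a uniform set of that size.

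Each tree has constant size. Each ideal has a constant number of generators of bounded weight, with coefficients in $\cL(\sigma KP_\infty)$. By Hermann's theorem \cite{Her}, an element of a polynomial ideal over a field can be written with multipliers whose degrees are bounded in terms of its degree, the degrees of the generators, and the number of variables. Hence, $\{Q\in\fa:|Q|_1\le D_2\}$ is found by linear algebra of constant size over $F$. All minors involved lie in $\cL(O(K)P_\infty)$, so they are determined by $O(K)$ terms of their expansions. To find $\cN_{j,c}$, apply $\psi_{j,c}$ to a basis, multiply by the inverse of a maximal submatrix whose determinant has the least valuation at $P_j$, and reduce. The scores take values in a finite set that does not depend on $K$. The solutions are found from a linear system of size $O(K)$ over $\F_q$. Therefore, the running time is polynomial.

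{\bf Analysis.} Start at the root of the tree. As long as possible, move to the first child that is strictly larger and vanishes at $f$. Each move increases the dimension of $\{Q\in\fa:|Q|_1\le D_0\}$, so there are at most $D_*$ moves. Let $\fa(S)$ be the final ideal, and let $\beta(S)$ be the least value that Lemma \ref{lm:mono} allows for it. Call $j\in[K]$ \emph{bad for $S$} if $\bar t_j>M\Phi(\beta)$ for this ideal and this $\beta$. The following lemma is proved in Appendix \ref{app:bad}.

\begin{lemma}[Few Bad Blocks]\label{lm:bad}
With probability $1-o(1)$, for all $f$, $(a_j)_j$, and $(p_j)_j$, one of the stored sets $S$ contains at most $6\eta K$ indices that are bad for $S$.
\end{lemma}

Fix this $S$, and let $\fa=\fa(S)$ and $\beta=\beta(S)$. Take $B$ and $\Omega$ from Lemma \ref{lm:mono}, and set $C=\lceil\log\Phi(\beta)\rceil$. All but at most $7\eta K$ indices are active.

First, we show that, for some $D$, there is a solution outside $\fa$. We use only the monomials of $\Omega$. We compare the numbers of unknowns and of conditions, summed over $0\le D\le D_0$ with the weights $(1-\xi)\xi^D$. Since $\dim\cL(\sigma KP_\infty)\ge\sigma K/2$ and $|\omega|_\beta\le D_0-\sigma$ on $\Omega$, the weighted number of unknowns is at least
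\[
\frac{\sigma K}2\sum_{\omega\in\Omega}\big(\xi^{|\omega|_\beta}-\xi^{D_0+1}\big)\ge\frac{\sigma K}8\Phi(\beta).
\]
By \eqref{eq:ncond}, the weighted number of conditions at an active index $j$ is at most
\[
\sum_b\zeta_j(\phi_j^+(b))\sum_{0\le l<\sigma e_j(b)}\xi^{-l}
\overset{\rm(a)}\le2\sigma\sum_b2^{e_j(b)}\zeta_j(\phi_j^+(b))
\overset{\rm(b)}\le\frac{2\sigma}{2^7}\Big(2^B\Phi(\beta+1)+\frac{\bar t_j}M\Big)
\overset{\rm(c)}\le\frac{3\sigma}{64}\Phi(\beta).
\]
Here, $b$ ranges over the vectors with $\phi_j^-(b)=a_j$; (a) sums a geometric series; (b) applies Lemma \ref{lm:local}(ii) to the vectors in $\cH_j$; and (c) uses the definitions of $B$ and $C$. Thus, for some $D$, there are more unknowns than conditions. The resulting nonzero solution is not in $\fa$, because $\Omega$ is independent modulo $\fa$.

The corresponding child is strictly larger than $\fa$. By the definition of $\fa(S)$, it does not vanish at $f$. Hence, some solution $Q$ has $Q(f)\ne0$. We now compare the zeros and the poles of $Q(f)$.

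Write $\sum_vk_v\deg_v\omega=k_u\deg\omega+\sum_v(k_v-k_u)\deg_v\omega$. By Lemma \ref{lm:poles}, \eqref{eq:genus}, and \eqref{eq:deg}, the number of poles of $Q(f)$, divided by $\sigma$, is at most
\[
K+256sK+k_u(B+s+4)+n(\Lambda+2)\sum_{v\ge u}(k_v-k_u)\ \le\ k_uB+n\Lambda\sum_{v\ge u}(k_v-k_u)+264sK .
\]
By Lemma \ref{lm:local}(i), the number of zeros, divided by $\sigma$, is at least the sum of $e_j(x_j)$ over the active $j$. Let $J$ be the set of active $j$ with $x_j\notin\cH_j$. For $j\in J$,
\[
e_j(x_j)\ge s\Lambda+wm+\log p_j(x_j)-\eta m-s\log(4\Lambda+12)-8 .
\]
For the other active indices, $e_j(x_j)\ge B-\eta m-7$. Therefore,
\begin{equation}\label{eq:zp}
(K-|J|)B+|J|(s\Lambda+wm)-\log\frac1{p^{(w)}(x_J)}\ \le\ k_uB+n\Lambda\sum_{v\ge u}(k_v-k_u)+10\eta N .
\end{equation}
In the error term, $7\eta N$ accounts for the inactive indices (as $B\le m$), $\eta N$ for the rounding to $\cP$, and $2\eta N$ for the remaining terms, by \eqref{eq:Lambda} and $s\le m/(2\Lambda)$.

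Suppose that $|J|\ge(\alpha_w+2\varepsilon)K$. Then
\begin{align*}
\log\frac1{p^{(w)}(x_J)}-wm|J|
&\overset{\rm(a)}\ge(|J|-K+k_u)(s\Lambda-B)+n\Lambda\sum_{v\ge u}(K-k_v)-10\eta N\\
&\overset{\rm(b)}\ge-2\varepsilon Ks\Lambda+\frac N{2U}\sum_{v\ge u}\alpha_{v/U}+4\varepsilon Ks\Lambda-12\eta N\\
&\overset{\rm(c)}>\frac N2\big(A(\alpha_w)-w\alpha_w\big).
\end{align*}
Here, (a) rearranges \eqref{eq:zp}; (b) uses $-2\varepsilon K-1\le|J|-K+k_u\le K$, $-s\le s\Lambda-B\le s\Lambda$, and the definition of $k_v$; and (c) uses \eqref{eq:area} and $2\varepsilon Ks\Lambda\ge\varepsilon N/U=13\eta N$. This contradicts \eqref{eq:cond}.

Hence, $|J|<(\alpha_w+2\varepsilon)K$. It follows that $x_j\in\cH_j$ for at least $(1-\alpha_w-2\varepsilon-7\eta)K\ge k_u+\varepsilon K$ indices, which proves Lemma \ref{lm:short}.

\section{Error Floors and List Decoding at the Gilbert--Varshamov Bound}\label{sec:floor}

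We now choose the smallest profile for which Theorem \ref{th:main}(ii) guarantees a relative distance $\delta$. Section \ref{sub:fstat} states the results, and Sections \ref{sub:list} and \ref{sub:floor} prove them.

\subsection{Main Result: Statement and Discussion}\label{sub:fstat}

For $\delta\in(0,1/2)$, let $\theta=\delta/(1-\delta)$, and define $\tau\in(0,\delta)$ and $Z^*(\delta)$ by
\begin{equation}\label{eq:tau}
h_2(\tau)=\frac{h_2(\delta)-\log(1-\delta)}2,\qquad Z^*(\delta)=\min\Big\{\theta,\ 2^{-h_2(2\tau)/(2\tau-\delta)}\Big\}.
\end{equation}

\begin{theorem}[Expurgated Bound in Polynomial Time]\label{th:floor}
Let $\delta\in(0,1/2)$ and $R<1-h_2(\delta)$. There is an efficient family of codes of rate at least $R$ such that, for every BMSC $W$ with $Z(W)\le Z^*(\delta)$,
\[
\Pe\le2\,Z(W)^{\delta N}.
\]
The code does not depend on $W$. The decoder uses $Z(W)$ and the log-likelihood ratios.
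\end{theorem}

\begin{theorem}[List Decoding Beyond the Johnson Radius]\label{th:list}
Let $\delta\in(0,1/2)$ and $R<1-h_2(\delta)$. There is an efficient family of codes $\cC$ of rate at least $R$ and minimum distance larger than $\delta N$ such that
\begin{equation}\label{eq:spec}
\sum_{x\in\cC\setminus\{0\}}\theta^{|x|-\delta N}<1 .
\end{equation}
Given any $z\in[0,1]^N$, the decoder lists all $x\in\cC$ with $\|x-z\|_1\le\tau N$. Furthermore,
\begin{equation}\label{eq:john}
\tau>\frac{1-\sqrt{1-2\delta}}2>\frac\delta2 .
\end{equation}
\end{theorem}

\begin{rmk}[Optimality of the Power of $Z(W)$]
On the erasure channel, a linear code of minimum distance $d$ has $\Pe\ge Z(W)^d/2$ under any decoder. Hence, a power larger than the GV distance in Theorem \ref{th:floor} would give binary linear codes that beat the asymptotic GV bound.
\end{rmk}

\begin{rmk}[Half the Distance Does Not Suffice]
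On a binary symmetric channel with small crossover probability, the probability of more than $\delta N/2$ errors exceeds $Z(W)^{\delta N}$ by a factor of about $2^{N(h_2(\delta/2)-\delta)}$. Thus, Theorem \ref{th:floor} relies on the strict inequality $2\tau>\delta$.
\end{rmk}

\begin{rmk}[Size of the Threshold]
For $\delta=0.11$, i.e., at rate about $1/2$, half the distance is $0.055$, the Johnson radius is $0.0584$, and $\tau\approx0.0617$. Here, $Z^*(\delta)$ is only about $2^{-40}$. At moderate rates, Theorem \ref{th:floor} therefore concerns the deep error floor region. As $\delta\to1/2$, we have $\tau\to1/2$ and $Z^*(\delta)\to1$.
\end{rmk}

\subsection{Proof of Theorem \ref{th:list}}\label{sub:list}

We need an elementary lemma, proved in Appendix \ref{app:ineq}.

\begin{lemma}[Properties of $\tau$]\label{lm:ineq}
The inequalities \eqref{eq:john} hold. Furthermore, $2h_2(\tau y/\delta)\le h_2(y)-\log(1-y)$ for all $y\in[\delta,1/2]$.
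\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{th:list}]
For $d>0$, let $A_d(\alpha)=\alpha h_2(\min\{d/\alpha,1/2\})$. Then $A_\delta$ is a profile, with $A_\delta'(\alpha)=-\log(1-\delta/\alpha)$ for $\alpha\ge2\delta$ and $A_\delta(1)=h_2(\delta)$. Apply Theorem \ref{th:main} to $A=A_\delta$, with $8\varepsilon\le1-h_2(\delta)-R$.

A given set of $\alpha K$ blocks supports at most $2^{NA_d(\alpha)}$ words of weight $dN$. As a function of $d$, $A_d(\alpha)$ is concave and nondecreasing, and its derivative at $d=\delta$ is at most $\log(1/\theta)$. By Theorem \ref{th:main}(ii), the expected number of codewords of weight $dN>0$ is therefore at most $2^{K-\varepsilon N}\theta^{-N\max(d-\delta,0)}$. By Markov's inequality, with probability $1-o(1)$,
\[
\sum_{x\in\cC\setminus\{0\}}\theta^{\max(|x|-\delta N,0)}<1 .
\]
This gives both the minimum distance and \eqref{eq:spec}.

Fix $w<1$ with $\alpha=\alpha_w<1$. Then $y=\delta/\alpha$ lies in $(\delta,1/2)$, and $w=-\log(1-y)$. Let $\lambda=\tau/(\alpha-\tau)<1$, and let $p^{(w)}(x)$ be proportional to $\lambda^{\|x-z\|_1}$. By convexity, $\lambda^{z_i}+\lambda^{1-z_i}\le1+\lambda$. Hence, if $\|x-z\|_1\le\tau N$ and $|J|\ge\alpha K$, then
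\begin{align*}
\log\frac1{p^{(w)}(x_J)}-wm|J|&\le\tau N\log\frac1\lambda+m|J|\big(\log(1+\lambda)-w\big)\\
&\overset{\rm(a)}\le\alpha N\big(h_2(\tau/\alpha)-w\big)
\overset{\rm(b)}\le\frac{\alpha N}2\big(h_2(y)-w\big),
\end{align*}
where (a) uses $\log(1+\lambda)=-\log(1-\tau/\alpha)\le w$, and (b) is Lemma \ref{lm:ineq}. This is \eqref{eq:cond}, so $x$ is in the list.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{th:floor}}\label{sub:floor}

\begin{IEEEproof}
Use the codes of Theorem \ref{th:list}. Write $Z=Z(W)$, and assume $Z>0$, the other case being trivial. Let $\vartheta=2\tau/(1-2\tau)$ and $\Gamma=2\ln(\vartheta/Z)$. As $\vartheta>\theta\ge Z$, we have $\Gamma>0$.

Let $L_i=\ln(W(y_i|0)/W(y_i|1))$, and let $z_i$ be the point of $[0,1]$ closest to $1/2-L_i/(2\Gamma)$. The decoder lists the codewords within distance $\tau N$ of $z$ and outputs the most likely one. It errs only if the transmitted word $x$ is not listed, or if another codeword is at least as likely as $x$.

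By the Bhattacharyya bound, \eqref{eq:spec}, and $Z\le\theta$, the second event has probability at most $\sum_{x'\in\cC\setminus\{0\}}Z^{|x'|}\le Z^{\delta N}$.

If the $i$-th transmitted bit is $0$, then $e^{\Gamma z_i}\le1+e^{(\Gamma-L_i)/2}$, and the right side has mean $1+e^{\Gamma/2}Z=1+\vartheta$. The case of a $1$ is symmetric. By the Chernoff bound,
\[
\Prob(\|x-z\|_1>\tau N)\le(1+\vartheta)^Ne^{-\Gamma\tau N}=2^{Nh_2(2\tau)}Z^{2\tau N}\le Z^{\delta N},
\]
where the last step uses $Z\le Z^*(\delta)$.
\end{IEEEproof}

\section{Error Exponent at All Rates}\label{sec:exp}

In this section, the channel is fixed and the profile is adapted to it.

\subsection{Main Result: Statement and Discussion}

\begin{theorem}[Error Exponent in Polynomial Time]\label{th:exp}
Let $W$ be a BMSC, let $E>0$, and assume that
\begin{equation}\label{eq:rate}
R<\int_0^12\alpha\,R_{\rm r}(E/\alpha)\,d\alpha .
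\end{equation}
Then there is an efficient family of codes of rate at least $R$ with $\Pe\le2^{-NE}$ over $W$.
\end{theorem}

\begin{rmk}[Comparison with the Blokh--Zyablov Exponent]
In the same notation, the Blokh--Zyablov bound is $R<\int_0^1R_{\rm r}(E/\alpha)\,d\alpha$, and random coding gives $R<R_{\rm r}(E)$. As $R_{\rm r}(E/\alpha)$ is nondecreasing in $\alpha$ and vanishes near $0$, the bound \eqref{eq:rate} is strictly better than the first whenever it is positive.

If $W$ has positive dispersion, then $I(W)-R_{\rm r}(E)\sim c\sqrt E$ as $E\to0$, for some $c>0$. The two integrals multiply this gap by $\int_0^1\alpha^{-1/2}d\alpha=2$ and by $\int_0^12\alpha^{1/2}d\alpha=4/3$, respectively. Hence, close to capacity, they give $1/4$ and $9/16$ of the optimal exponent.
\end{rmk}

\subsection{Proof of Theorem \ref{th:exp}}

\begin{IEEEproof}
Define
\[
\Psi(\alpha)=\alpha\big(1-R_{\rm r}(E/\alpha)\big),\qquad A(\alpha)=2\int_0^1\Psi(\alpha t)\,dt .
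\]
The function $\Psi$ is the minimum of $\alpha$ and of the affine functions $\ell_\rho(\alpha)=\alpha(1-E_0(\rho)/\rho)+E/\rho$, $\rho\in(0,1]$, whose slopes lie in $[0,1]$. Hence, $\Psi$ is concave and equals $\alpha$ near $0$. It follows that $A$ is a profile, that $A\ge\Psi$, and that $\alpha A'(\alpha)=2\Psi(\alpha)-A(\alpha)$. Furthermore, $1-A(1)$ is the integral in \eqref{eq:rate}. Apply Theorem \ref{th:main} with a small $\varepsilon$, and output the most likely codeword of the list.

Fix $w<1$ with $\alpha=\alpha_w<1$. As $A'(\alpha)=w<1$, we have $\Psi(\alpha)<\alpha$. Thus, $\Psi(\alpha)=\ell_\rho(\alpha)$ for some $\rho$. By concavity,
\[
w=\int_0^12t\,\Psi'(\alpha t)\,dt\ge1-\frac{E_0(\rho)}\rho .
\]
The right side of \eqref{eq:cond} equals $N(\Psi(\alpha)-w\alpha)$. Choose $p^{(w)}=\prod_ip_\rho(\cdot|y_i)$. By \eqref{eq:tilt} and Markov's inequality, the transmitted word violates \eqref{eq:cond} for a given $J$ with $|J|\ge\alpha K$ with probability at most
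\[
2^{m|J|(\rho-E_0(\rho)-\rho w)-\rho N(\Psi(\alpha)-w\alpha)}\le2^{\alpha N(\rho-E_0(\rho))-\rho N\Psi(\alpha)}=2^{-NE}.
\]
Hence, it is missing from the list with probability at most $U2^{K-NE}$.

It remains to bound the probability that another codeword is at least as likely. We may assume that $0$ is sent. Classify the other codewords by their set $J$ of nonzero blocks, and let $\alpha=|J|/K$. If $\Psi(\alpha)=\alpha$, then $A(\alpha)=\alpha$. By Theorem \ref{th:main}(ii), the code has no nonzero word with such an $\alpha$, except with probability $2^{K-\varepsilon N}$.

Otherwise, $A(\alpha)\ge\ell_\rho(\alpha)$ for some $\rho$. Given $y$, the expected number of codewords of class $J$ that are at least as likely as $0$ is at most $2^{-NA(\alpha)}/p_\rho(0_J|y)$. The probability that one exists is at most the $\rho$-th power of this quantity. By \eqref{eq:tilt}, its mean is at most $2^{-NE}$. We sum over $J$ and apply Markov's inequality over the code. With probability $1-o(1)$, this gives $\Pe\le(U+N)2^{N/m-NE}$.

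Finally, the integral in \eqref{eq:rate} is continuous in $E$. The claim follows by running the argument with a slightly larger $E$ and a large $m$.
\end{IEEEproof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that, in the error floor regime, polynomial-time decoding costs nothing with respect to the expurgated bound, at any rate. The reason is that codes on the GV bound can be list decoded beyond the Johnson radius. The same decoder improves the error exponent at all rates.

The main open question is whether the factor $1/2$ in \eqref{eq:cond} can be removed. This would allow the choice $A=\Psi$ in Section \ref{sec:exp}, up to smoothing, and would give the full random coding exponent. In our proof, derivatives of order about $\sigma$ are affordable only if $K/g$ is at least of order $\sigma$, and the Hasse--Weil bound limits $K/g$ to order $\sqrt q$. Hence, a different choice of curves does not help. It would also be interesting to obtain Theorem \ref{th:floor} with the quasi-linear complexity of polar codes.

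\appendix

\subsection{Proof of Lemma \ref{lm:poles}}\label{app:poles}

Let $P$ be a place with valuation $v$, local parameter $t$, and different exponent $d$. If $d=0$, then $P\ne P_\infty$ and $dX/dt$ is a unit. Hence, the expansion of $t(X+\Delta)$ has regular coefficients, and all $f^{[i]}$ are regular at $P$.

Let $d\ge1$, and write $X(t+t\gamma)=X+\sum_{l\ge1}a_l\gamma^l$. Set $\mu=v(X)$ if $P=P_\infty$, and $\mu=0$ otherwise. Then $v(a_l)\ge\mu$ for all $l$, and $v(a_1)=1+d+2\mu$. Let $r=v(a_1)-\mu\ge0$. With $\gamma=t^r\gamma'$, the equation $\sum_la_l\gamma^l=\Delta$ becomes
\[
\gamma'+\sum_{l\ge2}a_l'\gamma'^{\,l}=\frac\Delta{a_1t^r},\qquad v(a_l')\ge0 .
\]
We have $v(a_1t^r)=2+2d+3\mu\le4d$. Hence, $\gamma$ is a power series in $\Delta/t^{4d}$ with regular coefficients. The coefficients of $f(t+t\gamma)$, as a series in $\gamma$, have valuation at least $v(f)$. Therefore, $v(f^{[i]})\ge v(f)-4di$.

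\subsection{Proof of Lemma \ref{lm:layer}}\label{app:layer}

Identify $\F_q^n$ with $\F_{q^n}$, and $\cL(kP_\infty)^n$ with $\cL(kP_\infty)\otimes\F_{q^n}$. Let $f^{(i)}$ be obtained by raising the coefficients of $f$ in $\F_{q^n}$ to the power $q^i$, so that $f^{(i)}(P_j)=f(P_j)^{q^i}$.

Set $r=\lceil2^{\kappa+3}/\varepsilon\rceil$. Find $\chi_0,\dots,\chi_{r-1}\in\cL(\lfloor\varepsilon K/2\rfloor P_\infty)\otimes\F_{q^n}$, not all zero, such that $\sum_i\chi_i(P_j)c^{q^i}=0$ for every $j$ and every $c$ in the $j$-th subset. This is possible, since there are at least $r\varepsilon K/4>2^\kappa K$ unknowns over $\F_{q^n}$.

For each word that we seek, $\sum_i\chi_if^{(i)}$ has more zeros than poles, so it is zero. Divide this identity by the largest power of $T_j$ that divides all the $\chi_i$, and evaluate at $P_j$. Then $f(P_j)$ is a root of a known nonzero linearized polynomial of degree less than $q^r$. Thus, for \emph{every} $j$, it lies in a known $\F_2$-subspace $V_j$ of dimension at most $d=2\Lambda r$.

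Let $b=2\Lambda n\ge2d/\varepsilon$ and $t=\lceil4d/\varepsilon\rceil$. There are at most $2^{bdK}$ choices for $(V_j)_j$. For each choice, the probability that some $t$ independent vectors of $\prod_jV_j$ satisfy the $\lceil\varepsilon bK\rceil$ random checks is at most $2^{t(d-\varepsilon b)K}\le2^{-2bdK}$. Hence, with probability $1-o(1)$, the space $\cC_u\cap\prod_jV_j$ always has dimension less than $t$. We list it by Gaussian elimination.

\subsection{Proof of Lemma \ref{lm:mono}}\label{app:mono}

Order the monomials by $|\cdot|_\beta$ and then lexicographically. Let $\mathcal B_\beta$ be the set of monomials that are not, modulo $\fa$, linear combinations of smaller ones. It contains exactly $H_\beta(D)$ monomials of weight at most $D$, so $\Phi(\beta)=\sum_{\omega\in\mathcal B_\beta}\xi^{|\omega|_\beta}$. Any set of monomials that is independent modulo $\fa$ contains at most $H_{\beta'}(D)$ monomials with $|\omega|_{\beta'}\le D$. Hence, the sum of $\xi^{|\omega|_{\beta'}}$ over such a set is at most $\Phi(\beta')$.

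Let $\beta\ge2$, and draw $\omega\in\mathcal B_\beta$ with probability proportional to $\xi^{|\omega|_\beta}$. Taking $\beta'=\beta\mp1$ gives
\begin{equation}\label{eq:pm}
\Ex\big[2^{\pm\deg\omega/\sigma}\big]\le\frac{\Phi(\beta\mp1)}{\Phi(\beta)} .
\end{equation}
The set $\mathcal B_\beta$ is closed under taking divisors. Hence, for every monomial $\omega_0$,
\begin{equation}\label{eq:div}
\Prob(\omega_0\text{ divides }\omega)\le\xi^{|\omega_0|_\beta},
\end{equation}
with equality when $\fa=0$. In that case, the exponents in $\omega$ are independent geometric variables. The functions $|\omega|_\beta$, $2^{\deg_v\omega/\sigma}$, and $2^{\deg\omega/\sigma}$ are nonnegative combinations of the indicators of the events in \eqref{eq:div}. Thus, their means are at most those for $\fa=0$:
\begin{align*}
\Ex|\omega|_\beta&\le s\sum_{i\ge1}\frac i{2^{i/\sigma}-1}\le\frac{\pi^2s\sigma^2}{6\ln^22}<\frac{15}4s\sigma^2,\\
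\Ex\big[2^{\deg_v\omega/\sigma}\big]&\le\prod_{i\ge0}\Big(\frac{1-\xi^{i+\beta}}{1-\xi^{i+\beta-1}}\Big)^n=(1-\xi^{\beta-1})^{-n}\le(2\sigma)^n .
\end{align*}
In the same way, $\Ex[2^{\deg\omega/\sigma}]\le(2\sigma)^s$.

Let $\gamma(\beta)=\log(\Phi(\beta)/\Phi(\beta+1))\ge0$. By \eqref{eq:pm} and Jensen's inequality, $\gamma(\beta)\le\log\Ex[2^{\deg\omega/\sigma}]\le s(\Lambda+1)$. The $\Lambda+1$ differences $\gamma(\beta-1)-\gamma(\beta)$, $3\le\beta\le\Lambda+3$, sum to at most $\gamma(2)$. Hence, one of them is at most $s$. For this $\beta$, \eqref{eq:pm} gives $\Ex[2^{\deg\omega/\sigma}]\le2^{B+s+1}$.

By Markov's inequality, the required bounds on $|\omega|_\beta$, on $\deg\omega$, and on each $\deg_v\omega$ fail with probability at most $1/4$, $1/8$, and $2^{-n}\le1/(8U)$, respectively. Let $\Omega$ be the subset of $\mathcal B_\beta$ on which they all hold.

\subsection{Proof of Lemma \ref{lm:local}}\label{app:local}

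(i) Let $c=f(P_j)$ and $y_\nu=(f_\nu-c_\nu)/T_j\in\mathcal O_j$. For $i\ge1$, the Leibniz rule gives $f_\nu^{[i]}=y_\nu^{[i-1]}+T_jy_\nu^{[i]}$. Hence, for $Q'\in\fa$, the substitution $G_{\nu,i}=y_\nu^{[i-1]}$ turns $\psi_{j,c}(Q')$ into $Q'(f)=0$. By reducing modulo $T_j$, we see that every element of $\cN_{j,c}$ vanishes at the point $G_{\nu,i}=f_\nu^{[i]}(P_j)$. The value of $Q_l$ at this point is the coefficient of $T_j^l$ in $Q(f)$.

For (ii) and (iii), we use a standard fact. If $V\subseteq F^r$ is a subspace, then the reductions of the vectors in $V\cap\mathcal O_j^r$ form a subspace of $\F_q^r$ of the same dimension.

(ii) The substitution $\psi_{j,c}$ is triangular with nonzero diagonal. Hence, it maps $\{Q:|Q|_{\beta+1}\le D\}$ bijectively onto the polynomials in $F[G]$ of weight at most $D$. Apply the fact to the image of the elements of $\fa$ in this space. We obtain $H_{j,c}(D)\le H_{\beta+1}(D)$ for $D\le D_1$, and the claim follows by summing over $D$.

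(iii) Let $\mathcal X\subseteq\F_q^s$ be a product of $s$ sets of size at most $\lfloor\sigma/(\Lambda+3)\rfloor+1$, and let $D\le D_1$. Take a polynomial in $\F_q[Y]$ of weight at most $D+s\sigma$. For each $c\in\mathcal X$, substitute $Y_{\nu,0}=c_\nu$ and $Y_{\nu,i}=G_{\nu,i}$, $i\ge1$, and take the class modulo $\cN_{j,c}$. This defines a linear map into $\bigoplus_{c\in\mathcal X}\F_q[G]/\cN_{j,c}$.

Its kernel contains the reduction of every $Q\in\fa\cap\mathcal O_j[Y]$ with $|Q|_\beta\le D+s\sigma$. Thus, its rank is at most $H_\beta(D+s\sigma)$. The Lagrange interpolation polynomials of $\mathcal X$, in the variables $Y_{\nu,0}$, have weight at most $s\sigma$. Thus, its rank is at least $\sum_{c\in\mathcal X}H_{j,c}(D)$. Summing over $D$ gives $\sum_{c\in\mathcal X}\zeta_j(c)\le2^s\Phi(\beta)$. Finally, $\F_q^s$ can be partitioned into at most $(2q(\Lambda+3)/\sigma)^s$ such sets $\mathcal X$.

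\subsection{Proof of Lemma \ref{lm:bad}}\label{app:bad}

Fix the data $f$, $(a_j)_j$, $(p_j)_j$ before drawing the maps $\phi_j$. The data need not come from a codeword, and there are at most $(4|\cP|)^N$ choices. The ideal $\fa(S)$ is then proper, and it depends only on the maps $\phi_j$ with $j\in S$.

\emph{A block outside $S$ is rarely bad.} Let $j\notin S$, and condition on all maps except $\phi_j$. Suppose that $j$ is bad for $S$. Then the scores outside any set of at most $2^\kappa$ vectors sum to more than $M\Phi(\beta)$. Choosing vectors one at a time, each outside the span of the previous ones, we obtain
\[
\sum_{b_1,\dots,b_\kappa\text{ linearly independent}}t_j(b_1)\cdots t_j(b_\kappa)>(M\Phi(\beta))^\kappa .
\]
The images of linearly independent vectors under $\phi_j$ are independent and uniform. By Lemma \ref{lm:local}(iii), the left side has mean at most $(2^{-\eta m}M\Phi(\beta))^\kappa$. Hence, $j$ is bad with probability at most $2^{-\eta m\kappa}$.

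\emph{The ideal rarely changes.} Let $S$ grow along a chain of sets. On a stretch of the chain where a node of the tree is constant, the conditions attached to each index are constant. Hence, for each guess, the $F$-span of the solutions can only shrink, and the corresponding child changes at most $D_*$ times. By induction on the depth, the whole tree changes $O(1)$ times along the chain. The same is then true of $\fa(S)$ and $\beta(S)$.

\emph{Conclusion.} For a permutation $\pi$ of $[K]$, let $S_i=\{\pi(1),\dots,\pi(i)\}$. Set $r=\lceil\eta K\rceil$. Let $\Xi$ be the number of $i\in(K-r,K]$ such that $\pi(i)$ is bad for $S_{i-1}$. For a fixed $\pi$, reveal the maps in the order $\pi$. The first step gives
\[
\Prob(\Xi\ge\eta r)\le2^r\,2^{-\eta m\kappa\cdot\eta r}\le2^{-2N}(4|\cP|)^{-N}.
\]
Now let $\pi$ be uniform. By Markov's inequality and a union bound over the data, with probability $1-o(1)$ the maps are such that $\Prob_\pi(\Xi\ge\eta r)\le\eta$ for all the data. Then $\Ex_\pi\Xi\le2\eta r$.

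By the second step, the number of $i\in(K-r,K]$ such that $\pi(i)$ is bad for $S_i$ is at most $\Xi+O(1)$. Given $S_i$, the index $\pi(i)$ is uniform on $S_i$. Hence, for a set $S$ drawn as in the algorithm and for large $K$, the expected fraction of its elements that are bad for $S$ is at most $3\eta$. With probability at least $1/2$, there are at most $6\eta K$ of them. The probability that all the stored sets fail is at most $(8|\cP|)^{-N}$, and a last union bound over the data completes the proof.

\subsection{Proof of Lemma \ref{lm:ineq}}\label{app:ineq}

Let $p=(1-\sqrt{1-2\delta})/2$. Then $\delta=2p(1-p)<2p$. Apply the chain rule to two independent Bernoulli$(p)$ bits and their sum modulo $2$. With $p'=p^2/(1-\delta)$, this gives
\[
2h_2(p)=h_2(\delta)+\delta+(1-\delta)h_2(p').
\]
Hence, $\tau>p$ is equivalent to $\theta+h_2(p')<(1+\theta)\log(1+\theta)$.

We have $4p'(1-p')=\theta^2$. By Tops{\o}e's inequality $h_2(x)\le(4x(1-x))^{1/\ln4}$ \cite{Top}, we get $h_2(p')\le\theta^a$, where $a=1/\ln2$. It suffices to show that $\chi(t)=(1+t)\log(1+t)-t-t^a$ is positive on $(0,1)$. Note that $\chi(0)=\chi(1)=\chi'(1)=0$. The sign of $\chi''(t)$ is that of $t^{2-a}-(a-1)(1+t)$, which is concave, negative at $0$, and positive at $1$. Thus, $\chi$ is concave on some interval $[0,t_0]$ and strictly convex on $[t_0,1]$. Convexity gives $\chi>0$ on $[t_0,1)$, and concavity then gives $\chi>0$ on $(0,t_0]$. This proves \eqref{eq:john}.

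Let $r=\tau/\delta>1/2$. By expanding the logarithms in power series, we find that, for a constant $c$,
\[
\frac{\ln2}y\Big(h_2(y)-\log(1-y)-2h_2(ry)\Big)=c+(2r-1)\ln y+\sum_{i\ge1}\frac{i-1+2r^{i+1}}{i(i+1)}\,y^i .
\]
The right side is increasing in $y$, and the left side vanishes at $y=\delta$ by \eqref{eq:tau}. Hence, it is nonnegative on $[\delta,1/2]$.

\end{document}
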